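# A dimension-free quantum de Finetti theorem by repeated prediction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a $k$-extendible bipartite state, in any dimension, has a single separable approximation which serves all local observations at once. The error is at most $\sqrt{40\ln s/k}$ when the first party keeps a system of dimension $s$ and at least one party measures. Up to the value of the constant, this proves a conjecture of Brandão and Harrow, and the rate cannot be improved. The same construction shows that measurements on which three parties nearly agree can all be simulated by one measurement, at the price of a constant factor in the probability of disagreement. As an application, a third prover makes any two-prover game sound against entanglement, with a loss in the gap that is independent of the numbers of questions and answers.

## 1 Introduction

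This paper is about the following form of monogamy of entanglement. Suppose that a quantum system $A$ is correlated in the same way with each of $k$ systems $B_1,\dots,B_k$. We ask how well local observations can distinguish the state $\rho$ of $AB_1$ from the convex set of separable states.

The classical answers depend on dimension. The trace distance to the separable states is $O(d_B^2/k)$ [6]. Under one-way local measurements it is $O(\sqrt{\ln d_A/k})$ [4]; see also [15]. Dimension can be traded for the number of settings, since $k$ measurements on $B$ always admit a classical model [20].

Brandão and Harrow [5] removed both parameters when the choices of the two parties are *independent*. They proved that for a random channel $\mathcal E$ from $A$ to a system $X$,

$$\min_{\sigma\ \mathrm{separable}}\ \max_{\Lambda}\ \mathbf E_{\mathcal E}\,\|(\mathcal E\otimes\Lambda)(\rho-\sigma)\|_1\le\sqrt{2\ln d_X/k},\tag{1}$$

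where $\Lambda$ runs over measurements on $B$. They conjectured that (1) remains true with the maximum moved inside the expectation. This is the version needed when the choices are correlated, as they are in multi-prover proof systems. To our knowledge, no bound depending only on $d_X$ and $k$, and vanishing as $k\to\infty$, was available for it.

We prove the conjectured inequality with 40 in place of 2, and with the expectation replaced by a maximum. No constant below 2 is possible. We do not determine whether 2 itself is attainable.

Our way of arguing has a parallel in the work of Goldenshluger, Juditsky and Nemirovski on testing convex hypotheses [8]. There a test is represented by a *detector* and judged by an exponential moment. This moment is concave in the unknown parameter, so a construction made at one reference point serves a whole convex family, and a saddle point supplies the least favorable reference. In our setting the concavity is Lieb's theorem [17]. Linearizing at the state of the $B$-systems gives a *predictor* of some systems from others, valid for all detectors and all $A$. A saddle point then removes the dependence on the state.

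Several ingredients are borrowed. The linearized inequality is Lieb's triple matrix inequality [17], and the associated operator division was used for decoding in [2]. Chain rules and trace inequalities were applied to monogamy in [3, 4, 5]. Recovery maps were iterated to build extensions in [16]. For mixtures of i.i.d. states, a recovery measurement followed by a minimax step gives the dimension-free bias bound of [12]; see also [9]. In that case the hidden classical variable is given, while here it has to be constructed.

The new step is to run several predictors in parallel, so that the number of systems *grows*, and then to rebuild the predictors from the enlarged state. The errors of successive rounds form a geometric series.

Section 2 contains the main theorem and the construction. Section 3 treats three parties which nearly agree. Section 4 applies both results to games. The longer proofs are collected in the appendix.

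## 2 Situation and main result

### 2.1 Assumptions and goal

All systems are finite-dimensional, and $d_X$ is the dimension of $X$. A *channel* is a completely positive trace-preserving map. A *measurement* is a channel $W\mapsto\sum_b\operatorname{tr}(E_bW)|b\rangle\langle b|$, where $\{E_b\}$ is a POVM. A *measure-and-prepare* (m.p.) channel has the form $W\mapsto\sum_z\operatorname{tr}(M_zW)\beta_z$, with a POVM $\{M_z\}$ and states $\beta_z$. Applied to one half of a state, it produces a separable state.

We call the factors of $B^n$ *sites*. An operator on $AB^n$ is *symmetric* if it is invariant under permutations of the sites, and $\mathcal S$ denotes averaging over these permutations. For symmetric $\rho$, we write $\rho_j$ for the marginal on $A$ and $j$ sites; $A$ may be absent. The $k$-*extendible* states are the marginals $\rho_1$ of symmetric states on $AB^k$.

A pair of channels $\mathcal E:A\to X$, $\Lambda:B\to Y$ is an *observation scheme* if at least one of them is a measurement. Our goal is a separable state that is close to $\rho_1$ in every observation scheme.

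We use three standard facts.

- **F1** [17]. For Hermitian $H$, the function $W\mapsto\operatorname{tr}\exp(H+\ln W)$ is concave on $W\succ0$.
- **F2** (forms of strong subadditivity [18]). The conditional mutual information $I(P;Q|U)$ does not increase when a channel is applied to $Q$. Conditional entropies satisfy $S(X|U)+S(X|V)\ge0$ for every state on $XUV$.
- **F3** [7, 10]. A state that is $n$-extendible for all $n$ is separable. A channel is m.p. if and only if its Choi state is separable. In particular, the m.p. channels between two given systems form a convex compact set.

### 2.2 Main result

**Theorem 2.1.** *Let $k\ge2$.*

(i) *For every symmetric state $\tau$ on $B^k$ there is an m.p. channel $\mathcal M:B^k\to B$ with the following property. Whenever $\rho$ is a symmetric state on $AB^k$ with $\operatorname{tr}_A\rho=\tau$, the separable state $\sigma=(\mathrm{id}\otimes\mathcal M)\rho$ satisfies*

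$$\|(\mathcal E\otimes\Lambda)(\rho_1-\sigma)\|_1\le\sqrt{\frac{40\ln d_X}{k}}\tag{2}$$

*for all observation schemes $(\mathcal E,\Lambda)$.*

(ii) *Let $\kappa(k,s)=\mathbf E\max_{a\le s}\frac1k\sum_{l=1}^k\xi_{al}$, where the $\xi_{al}$ are independent uniform signs. For every $s\ge2$ and $\eta>0$ there are a $k$-extendible state $\rho_1$ and a random pair of measurements with $d_X=s$ such that, for every separable $\sigma$, the left side of (2) has mean at least $\kappa(k,s)-\eta$. Consequently, 40 cannot be replaced by a constant smaller than 2.*

(iii) *Let $E_1,\dots,E_M$ be Hermitian operators on $B$ of norm at most 1, and let $\bar E_i$ be the average of $E_i$ over the $k$ sites. There is an m.p. channel $\mathcal M:B^k\to B$ such that, in operator norm,*

$$\max_{i\le M}\|\mathcal M^*(E_i)-\bar E_i\|\le\sqrt{\frac{40\ln(2M)}{k}}.$$

**Remarks.** In (i), $\sigma$ does not depend on the scheme. Maximizing (2) over $\Lambda$ and averaging over $\mathcal E$ therefore gives the conjectured version of (1), with constant 40.

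One of the parties has to measure. The antisymmetric state on $\mathbb C^d\otimes\mathbb C^d$ is $(d-1)$-extendible, yet its $\|\cdot\|_1$-distance to the separable states is at least 1.

Item (iii) says that one measurement estimates $M$ averages with bias $O(\sqrt{\ln(2M)/k})$ on *every* input, entangled or not. For i.i.d. inputs this is the bias bound of [12].

### 2.3 Predictors

For $\tau\succ0$, let

$$D_\tau(W)=\int_0^\infty(\tau+r)^{-1}W(\tau+r)^{-1}\,dr$$

be the derivative of the logarithm at $\tau$. It plays the role of the likelihood ratio $W/\tau$. The map $D_\tau$ is completely positive and self-adjoint for the trace inner product, and $D_\tau(\tau)=I$.

Let $\tau\succ0$ be a symmetric state on $B^n$, and let $0\le j<n$. The *predictor* $\mathcal P_j:B^j\to B^{n-j}$ associated with $\tau$ is

$$\mathcal P_j(W)=\operatorname{tr}_{1,\dots,j}\big[(D_{\tau_j}(W)\otimes I)\,\tau\big].\tag{3}$$

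For $j=0$ it prepares $\tau$. A predictor preserves the trace, has symmetric outputs, and maps $\tau_j$ to $\tau_{n-j}$. For diagonal states it samples the remaining sites from their conditional distribution.

A predictor need not be a channel. Call a map a *co-channel* if it is transposition followed by a channel. Conjugating a completely positive map by transpositions keeps it completely positive. It follows that:

- co-channels are positive;
- they are closed under mixtures, tensor products with each other, and composition with channels;
- the composition of two co-channels is a channel.

The map $W\mapsto\operatorname{tr}_{1,\dots,j}[(W^T\otimes I)\tau]$ is completely positive, because its Choi matrix is $\tau$. Hence **every predictor is a co-channel**. This is what allows us to run predictors in parallel. Since $\tau^{\otimes r}\succ0$, formula (3) also shows that $\mathcal P_j^{\otimes r}$ maps states to positive definite states.

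The quality of prediction is described by the next statement.

**Lemma 2.1.** *Let $\theta$ be a state on $PUQ$ with $\theta_U\succ0$. Define an operator $\widehat\theta$ on $PQ$ by*

$$\operatorname{tr}\widehat\theta\,(V\otimes W)=\operatorname{tr}\Big[\operatorname{tr}_P(V\theta_{PU})\;D_{\theta_U}\big(\operatorname{tr}_Q(W\theta_{UQ})\big)\Big].\tag{4}$$

*If $\theta$ is classical on $P$ or on $Q$, then $\|\theta_{PQ}-\widehat\theta\|_1^2\le2I(P;Q|U)_\theta$.*

### 2.4 Repeated prediction

Let $n\ge2$ and $m=\lceil n/5\rceil$. Given a symmetric state $\tau\succ0$ on $B^n$, define $\mathcal C_\tau:B^n\to B^{4n}$ as follows.

1. Draw $j$ uniformly from $\{0,\dots,m-1\}$. Keep five disjoint blocks of $j$ sites and discard the other sites.
2. Apply $\mathcal P_j$ to each block.
3. Permute the resulting $5(n-j)$ sites at random and keep $4n$ of them.

These steps are possible because $j<n/5$. The map $\mathcal C_\tau$ is a co-channel with symmetric outputs, and $\mathcal C_\tau(\tau)\succ0$.

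**Proposition 2.1.** *Let $\omega$ be a symmetric state on $XB^n$ with $\operatorname{tr}_X\omega=\tau$, and let $\omega'=(\mathrm{id}\otimes\mathcal C_\tau)\omega$. Let $\Lambda$ be a channel on $B$. If $\omega$ is classical on $X$, or $\Lambda$ is a measurement, then*

$$\|(\mathrm{id}\otimes\Lambda)(\omega_1-\omega'_1)\|_1\le\sqrt{10\ln d_X/n}.$$

**Proof.** Predictors preserve the trace, so the marginal on $X$ and one output site involves only the predictor that produced this site. Thus

$$\omega'_1=\frac1m\sum_{j<m}\zeta^j,\qquad \zeta^j=[(\mathrm{id}\otimes\mathcal P_j)\omega_j]_1.$$

Let $\theta$ be $\omega_{j+1}$ with $\Lambda$ applied to the last site. Take $P=X$, $U=B^j$, and let $Q$ be the output of $\Lambda$. By (3), (4) and self-adjointness of $D_{\tau_j}$, we have $\widehat\theta=(\mathrm{id}\otimes\Lambda)\zeta^j$. Lemma 2.1 and F2 give

$$\|(\mathrm{id}\otimes\Lambda)(\omega_1-\zeta^j)\|_1^2\le2I(X;B_{j+1}|B^j)_\omega .$$

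By the chain rule, the right sides sum over $j<m$ to $2I(X;B^m)$.

Since $2m\le n$, there are two disjoint blocks of $m$ sites. By symmetry and F2, $S(X|B^m)\ge0$, so $I(X;B^m)\le\ln d_X$. The triangle and Cauchy–Schwarz inequalities now bound the norm in question by $\sqrt{2\ln d_X/m}$, and $m\ge n/5$. ∎

To prove Theorem 2.1(i), we apply this step with $n=k,4k,16k,\dots$, each time using the state produced by the previous step.

## 3 Three-party case

With few sites, the small factor $1/k$ can be replaced by near agreement of the parties. For a state $\theta$ on $B^2$ and a POVM $\mathsf E=\{E_a\}$, let

$$\operatorname{dis}(\theta,\mathsf E)=1-\sum_a\operatorname{tr}\theta\,(E_a\otimes E_a)$$

be the probability that the two sites give different outcomes.

**Theorem 3.1.** *For every symmetric state $\rho$ on $B^3$ there is an m.p. channel $\mathcal M:B\to B$ such that, for all POVMs $\mathsf E$,*

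$$\operatorname{dis}\big((\mathrm{id}\otimes\mathcal M)\rho_2,\mathsf E\big)\le700\,\operatorname{dis}(\rho_2,\mathsf E).$$

Thus a party may measure its system before it learns which POVM is required. The third site cannot be dropped. The two halves of an EPR pair agree perfectly in both the computational and the Hadamard basis, and no separable state does so.

## 4 Case studies

In a two-prover game $G$, a referee draws questions $(x,y)$ from an arbitrary joint distribution. It sends $x$ to Alice and $y$ to Bob, and checks a predicate of the questions and the answers $a,b$. We write $\operatorname{val}$ for the best winning probability of classical provers. We write $\operatorname{val}^*$ for the supremum over provers sharing finite-dimensional entangled states. Provers sharing a separable state win with probability at most $\operatorname{val}(G)$.

We use the following symmetrization. If some provers hold systems $B_1,\dots,B_k$, embed each system in $B=\bigoplus_lB_l$, permute the systems at random, and take direct sums of the provers' POVMs. The state becomes symmetric. Querying fixed sites then amounts to querying randomly chosen distinct provers.

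### 4.1 Games with many provers

Let $G_k$ be played by Alice and $k$ Bobs, with $y$ sent to one Bob chosen uniformly.

**Proposition 4.1.** *If Alice has $s$ possible answers, then*

$$\operatorname{val}(G)\le\operatorname{val}^*(G_k)\le\operatorname{val}(G)+\sqrt{10\ln s/k}.$$

*If the predicate has the form $f_{xy}(a)=g_{xy}(b)$, as in projection games, the last term may be replaced by $\sqrt{40\ln2/k}$, whatever the answer sets.*

**Proof.** The first inequality is clear. After symmetrization, a strategy for $G_k$ becomes a strategy for $G$ with a $k$-extendible state. Replace this state by $\sigma$ from Theorem 2.1(i). For every $(x,y)$, the winning probability changes by at most half the bound (2).

For the last claim, write $1[f=g]=\mathbf E_h\,h(f)h(g)$, where $h$ is a uniformly random sign function. Apply (2) to Alice's two-outcome measurement with outcome $h(f_{xy}(a))$. ∎

The corresponding bound in [5] requires $x$ and $y$ to be independent.

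### 4.2 Games with three provers

Kempe, Kobayashi, Matsumoto, Toner and Vidick [14] proposed to limit the use of entanglement by adding a third prover and a consistency check. In their analysis the gap shrinks polynomially with the number of questions.

Consider the following version $G'$ of their construction. The referee draws $(x,y)$ and a random ordered pair of distinct provers out of three. The second prover receives $y$, marked as a question for Bob. With probability $1/2$, the first receives $x$, marked as a question for Alice, and the predicate of $G$ is checked. Otherwise the first receives the same message as the second, and their answers must coincide.

**Proposition 4.2.** *For every game $G$,*

$$\frac{1-\operatorname{val}(G)}{1400}\le1-\operatorname{val}^*(G')\le\frac{1-\operatorname{val}(G)}2 .$$

**Proof.** For the right inequality, all provers follow the same optimal deterministic strategy for $G$.

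For the left one, take a symmetrized strategy for $G'$. Let $\epsilon_1$ and $\epsilon_2$ be its failure probabilities in the predicate check and the consistency check. Let $\mathcal M$ be given by Theorem 3.1. Measure site 1 with Alice's POVM for $x$, and site 2 with Bob's POVM for $y$. To site 3 apply $\mathcal M$ and then Bob's POVM for $y$. Call the outcomes $a,b,b'$.

The pair $(a,b)$ loses with probability $\epsilon_1$, and $b\ne b'$ with probability at most $700\epsilon_2$. The pair $(a,b')$ comes from a separable state. Hence

$$1-\operatorname{val}(G)\le\epsilon_1+700\epsilon_2\le1400\cdot\frac{\epsilon_1+\epsilon_2}2.\qquad∎$$

### 4.3 Hardness of approximation

By the PCP theorem [1], for some $\gamma>0$ it is NP-hard to distinguish $\operatorname{val}(G)=1$ from $\operatorname{val}(G)\le1-\gamma$. This holds for explicitly given projection games with answer sets of constant size. By parallel repetition [19], $1-\gamma$ can be replaced with any positive constant. Propositions 4.1 and 4.2 therefore imply the following.

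**Corollary 4.1.** *For explicitly given games with answer sets of constant size, the following problems are NP-hard under polynomial-time reductions:*

- *distinguishing $\operatorname{val}^*=1$ from $\operatorname{val}^*\le1-\gamma/1400$, with three provers;*
- *for any fixed $\epsilon\in(0,1)$, distinguishing $\operatorname{val}^*=1$ from $\operatorname{val}^*\le\epsilon$, with $O(\epsilon^{-2})$ provers of whom two are queried.*

**Remark.** That the conjecture would imply such hardness was observed in [5]. The established route to a constant gap analyzes particular algebraic tests against entangled provers [11]. NP-hardness for three provers was stated in [21], but its analysis of the low-degree test contained an error. The substitute in [13] gives games of quasi-polynomial size. The argument above uses the classical game as a black box.

## A Proofs

### A.1 Proof of Lemma 2.1

**1⁰.** Formula (4) is symmetric in $P$ and $Q$, so we may assume $\theta=\sum_b\theta^b\otimes|b\rangle\langle b|_Q$. Mixing $\theta$ with $(I/d_P)\otimes\theta_U\otimes(I/d_Q)$ leaves $\theta_U$ unchanged. By continuity, we may therefore assume that all $\theta^b\succ0$. We have

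$$\widehat\theta=\sum_bq_b\otimes|b\rangle\langle b|,\qquad q_b=\operatorname{tr}_U\big[\theta_{PU}\,(I\otimes D_{\theta_U}(\theta^b_U))\big].$$

The operators $D_{\theta_U}(\theta_U^b)$ form a POVM, so $\widehat\theta$ is a state.

**2⁰.** We claim that every Hermitian detector $\phi=\sum_b\phi_b\otimes|b\rangle\langle b|$ on $PQ$ satisfies

$$\operatorname{tr}\theta_{PQ}\phi-\ln\operatorname{tr}\widehat\theta e^{\phi}\le I(P;Q|U).\tag{5}$$

Put $W_0=I\otimes\theta_U$ and $g(W)=\operatorname{tr}\exp(\ln\theta_{PU}-\ln W_0+\ln W)$. Apply the Gibbs inequality $\operatorname{tr}\theta(H-\ln\theta)\le\ln\operatorname{tr}e^H$ to $H=\phi+\ln\theta_{PU}+\ln\theta_{UQ}-\ln\theta_U$. This gives

$$\operatorname{tr}\theta_{PQ}\phi-I(P;Q|U)\le\ln\sum_bg(e^{\phi_b}\otimes\theta_U^b).$$

The function $g$ is homogeneous of degree one, and concave by F1. It is therefore dominated by its derivative at $W_0$:

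$$g(W)\le g'(W_0)[W]=\operatorname{tr}\theta_{PU}D_{W_0}(W).$$

For $W=e^{\phi_b}\otimes\theta^b_U$, the right side equals $\operatorname{tr}q_be^{\phi_b}$. Summing over $b$ proves (5).

**3⁰.** Let $\lambda=\|\theta_{PQ}-\widehat\theta\|_1$, and let $Z$ be the sign of $\theta_{PQ}-\widehat\theta$. It is block diagonal with spectrum in $[-1,1]$. Hoeffding's lemma gives

$$\ln\operatorname{tr}\widehat\theta e^{\lambda Z}\le\lambda\operatorname{tr}\widehat\theta Z+\lambda^2/2.$$

Taking $\phi=\lambda Z$ in (5), we get $\lambda^2/2\le I(P;Q|U)$. ∎

### A.2 Proof of Theorem 2.1

**1⁰.** Assume first that $\tau\succ0$. Define

$$\mathcal G_0=\mathrm{id},\qquad\tau^{(t)}=\mathcal G_t(\tau),\qquad\mathcal G_{t+1}=\mathcal C_{\tau^{(t)}}\circ\mathcal G_t.$$

Each $\tau^{(t)}$ is a positive definite symmetric state on $4^tk$ sites. Let $\mathcal M_t$ be $\mathcal G_t$ followed by discarding all sites but one.

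For even $t\ge2$, the map $\mathcal G_t$ is a channel with symmetric outputs. Hence the Choi state of $\mathcal M_t$ is $4^tk$-extendible. Let $\mathcal M$ be a limit point of these channels. For each $n$ the set of $n$-extendible states is closed, so $\mathcal M$ is m.p. by F3. It depends on $\tau$ only.

**2⁰.** Fix $\rho$ and a scheme $(\mathcal E,\Lambda)$. Put $\omega^{(t)}=(\mathcal E\otimes\mathcal G_t)\rho$. Let $T$ be transposition on $X$, taken in the outcome basis if $\mathcal E$ is a measurement.

The tensor product of $T$ with a co-channel maps states to states. By induction, $T^t\omega^{(t)}$ is a symmetric state whose marginal on the sites is $\tau^{(t)}$. It is classical on $X$ if $\mathcal E$ is a measurement. Proposition 2.1 gives

$$\big\|T^t(\mathrm{id}\otimes\Lambda)(\omega^{(t)}_1-\omega^{(t+1)}_1)\big\|_1\le2^{-t}\sqrt{10\ln d_X/k}.$$

The factor $T^t$ does not affect this norm. If $\mathcal E$ is a measurement, $T$ acts trivially. If $\Lambda$ is a measurement, $T$ transposes the blocks of a block diagonal operator.

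Now $\omega_1^{(0)}=(\mathcal E\otimes\mathrm{id})\rho_1$ and $\omega_1^{(t)}=(\mathcal E\otimes\mathcal M_t)\rho$. Summing over $t$ and passing to the limit proves (2).

**3⁰.** For singular $\tau$, let $\pi$ be the maximally mixed state on $B^k$. Apply the above to $(1-\eta)\tau+\eta\pi$ and its extension $(1-\eta)\rho+\eta\rho_A\otimes\pi$. By F3, the resulting channels have an m.p. limit point as $\eta\to0$, chosen independently of $\rho$. It satisfies (2). This proves (i).

**4⁰.** To prove (ii), let $B$ consist of $N\ge s$ qubits, with basis indexed by $b\in\{\pm1\}^N$. Let $A$ consist of $k$ registers, each maximally entangled with one site. Obtain $\rho$ by symmetrizing over the sites.

For a unitary $U$, let $\Lambda_U$ measure in the basis $U|b\rangle$. Let $\mathcal E_U$ measure every register in the complex conjugate basis, obtaining $b^1,\dots,b^k$, and output an index $a\le s$ maximizing $\sum_lb^l_a$. Give the outcomes $(a,b)$ the score $b_a\in\{\pm1\}$.

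Under $\rho_1$, the outcome $b$ equals $b^l$ for a uniform $l$, so the mean score is $\kappa(k,s)$. Under a pure product state $\alpha\otimes\beta$, the mean score is at most $\sum_{a\le s}|\operatorname{tr}\beta UZ_aU^*|$, where $Z_a|b\rangle=b_a|b\rangle$. For Haar distributed $U$, each term has second moment $1/(2^N+1)$. By convexity, every separable $\sigma$ satisfies

$$\mathbf E_U\|(\mathcal E_U\otimes\Lambda_U)(\rho_1-\sigma)\|_1\ge\kappa(k,s)-s\,2^{-N/2}.$$

Taking $N$ large proves the first claim of (ii). As $k\to\infty$, the quantity $\sqrt k\,\kappa(k,s)$ tends to the expected maximum of $s$ independent standard Gaussians. This is $(1+o(1))\sqrt{2\ln s}$ as $s\to\infty$, which proves the second claim.

**5⁰.** To prove (iii), let $X$ be a classical system with values $(i,\chi)\in\{1,\dots,M\}\times\{\pm1\}$. Consider

$$\Phi(\mathcal M,\omega)=\sum_{i,\chi}\chi\operatorname{tr}\omega^{i\chi}\big(\bar E_i-\mathcal M^*(E_i)\big).$$

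Here $\omega=\sum|i\chi\rangle\langle i\chi|\otimes\omega^{i\chi}$ runs over states on $XB^k$, and $\mathcal M$ runs over m.p. channels with $\mathcal M\circ\mathcal S=\mathcal M$. Both sets are convex and compact, and $\Phi$ is affine in each argument, so there is a saddle point.

Symmetrizing $\omega$ does not change $\Phi$. For symmetric $\omega$, apply (i) with $\mathcal E$ reading $X$ and $\Lambda=\mathrm{id}$, and replace the resulting $\mathcal M$ by $\mathcal M\circ\mathcal S$. The operator $\sum\chi|i\chi\rangle\langle i\chi|\otimes E_i$ has norm at most 1, so

$$\min_{\mathcal M}\Phi(\mathcal M,\omega)\le\sqrt{40\ln(2M)/k}.$$

The saddle value obeys the same bound. Since $\max_\omega\Phi(\mathcal M,\omega)=\max_i\|\bar E_i-\mathcal M^*(E_i)\|$, (iii) follows. ∎

### A.3 Proof of Theorem 3.1

By continuity and the compactness in F3, we may assume $\rho\succ0$. Fix a Hermitian operator $E$ on $B$; the maps constructed below do not depend on it. Put $q=\operatorname{tr}\rho_1E^2$. For a symmetric state $\tau$ with $\tau_1=\rho_1$, let

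$$v(\tau)=q-\operatorname{tr}\tau_2(E\otimes E)=\tfrac12\operatorname{tr}\tau_2(E\otimes I-I\otimes E)^2\ge0.$$

**1⁰.** Let $\tau\succ0$ be such a state on $3m$ sites, and let $v=v(\tau)$. Write $\mathcal P=\mathcal P_m:B^m\to B^{2m}$ for its predictor, and $D=D_{\tau_m}$.

Equip the Hermitian operators on $B^m$ with the inner product $\langle V,W\rangle=\operatorname{tr}VD^{-1}(W)$ and the corresponding norm $\|\cdot\|_\tau$. In an eigenbasis of $\tau_m$, the map $D^{-1}$ multiplies matrix entries by logarithmic means of eigenvalues. These do not exceed the arithmetic means, so

$$\|V\|_\tau^2\le\operatorname{tr}\tau_mV^2.$$

Define $KW=D\big(\operatorname{tr}_{m+1,\dots,2m}[(I\otimes W)\tau_{2m}]\big)$. Then

$$\langle V,KW\rangle=\operatorname{tr}\tau_{2m}(V\otimes W),$$

so $K$ is self-adjoint. As a map on matrices, $K$ is positive and unital, so it does not increase the operator norm. Its spectrum therefore lies in $[-1,1]$.

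Let $F$ be the average of $E$ over $m$ sites. By (3) and symmetry of $\tau$, the adjoint $\mathcal P^*$ maps $E$, placed on any output site, to $KF$. Also,

$$\langle F,KF\rangle=q-v,\qquad\|F\|_\tau^2\le q-v+v/m\le q.$$

Since $r-r^3\le2(1-r)$ on $[-1,1]$, we obtain

$$\langle F,(1-K)F\rangle\le v/m,\qquad q-\langle F,K^3F\rangle\le(1+2/m)\,v.\tag{6}$$

Now apply $\mathcal P$ to two or three disjoint blocks of $\tau$. Two sites produced by the same predictor are in the state $\tau_2$. For sites produced by different predictors, the mean of $E\otimes E$ is

$$\operatorname{tr}\tau_{2m}(KF\otimes KF)=\langle F,K^3F\rangle.$$

Thus the symmetrized output $\tau'$ satisfies

$$\tau'\succ0,\qquad\tau'_1=\rho_1,\qquad v(\tau')\le(1+2/m)\,v(\tau).\tag{7}$$

**2⁰.** Let $\mathcal P:B\to B^2$ be the predictor of $\rho$. Let $\mathcal G_0:B\to B^3$ be $\mathcal S\circ(\mathcal P\otimes\mathcal P)\circ\mathcal P$ followed by discarding one site. This is a channel. Define

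$$\tau^{(t)}=\mathcal G_t(\rho_1),\qquad\mathcal G_{t+1}=\mathcal S\circ(\mathcal P^{(t)})^{\otimes3}\circ\mathcal G_t,$$

where $\tau^{(t)}$ has $3\cdot2^t$ sites and $\mathcal P^{(t)}$ is its predictor with $m=2^t$.

Write $v_*=v(\rho)$ and $v_t=v(\tau^{(t)})$. Since $\mathcal P(\rho_1)=\rho_2$, relation (7) gives $v_0\le3v_*$ and $v_{t+1}\le(1+2^{1-t})v_t$. The product of the factors $1+2^{1-t}$ over $t\ge0$ is at most $6e<17$. Hence

$$v_t\le51v_*\quad\text{for all }t.\tag{8}$$

**3⁰.** Let $\mathcal M_t$ be the one-site marginal of $\mathcal G_t$, and put

$$w_t=q-\operatorname{tr}\rho_2\big(E\otimes\mathcal M_t^*(E)\big).$$

In the notation of 1⁰ for $\tau=\rho$ and $m=1$, we have $\mathcal M_0^*(E)=K^2E$. By (6), $w_0=q-\langle E,K^3E\rangle\le3v_*$.

Next use the notation of 1⁰ for $\tau=\tau^{(t)}$ and $m=2^t$. Let $E=\sum_\lambda\lambda\Pi_\lambda$ be the spectral decomposition. Let $\gamma_\lambda$ be the $m$-site marginal of the symmetric operator $\mathcal G_t(\operatorname{tr}_1[(\Pi_\lambda\otimes I)\rho_2])$. Since $\mathcal G_t$ is positive and trace-preserving,

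$$\gamma_\lambda\succeq0,\qquad\sum_\lambda\gamma_\lambda=\tau_m,\qquad\operatorname{tr}\gamma_\lambda=\operatorname{tr}\rho_1\Pi_\lambda.$$

For $u=\sum_\lambda\lambda D(\gamma_\lambda)$ we have $\langle u,W\rangle=\sum_\lambda\lambda\operatorname{tr}\gamma_\lambda W$. Therefore

$$\langle u,F\rangle=q-w_t,\qquad\langle u,KF\rangle=q-w_{t+1}.$$

The numbers $p(\lambda,\lambda')=\operatorname{tr}\gamma_\lambda D(\gamma_{\lambda'})$ form a probability distribution with both marginals equal to $(\operatorname{tr}\gamma_\lambda)_\lambda$. By Cauchy–Schwarz,

$$\|u\|_\tau^2=\sum_{\lambda,\lambda'}\lambda\lambda'p(\lambda,\lambda')\le q.$$

It follows that $\|u-F\|_\tau^2\le2w_t$, and in particular $w_t\ge0$.

By (6) and $0\le1-K\le2$, we also have $\|(1-K)F\|_\tau^2\le2v_t/m$. Consequently,

$$w_{t+1}-w_t=\langle u-F,(1-K)F\rangle+\langle F,(1-K)F\rangle\le2\sqrt{w_tv_t/m}+v_t/m.$$

Equivalently, $\sqrt{w_{t+1}}\le\sqrt{w_t}+\sqrt{v_t/2^t}$. Together with (8), this gives

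$$w_t\le\Big(\sqrt3+\frac{\sqrt{51}}{1-2^{-1/2}}\Big)^2v_*\le700\,v_*\quad\text{for all }t.$$

**4⁰.** As in A.2, a limit point $\mathcal M$ of the channels $\mathcal M_t$ with even $t$ is m.p. For every Hermitian $E$, it satisfies

$$\operatorname{tr}\rho_1E^2-\operatorname{tr}\rho_2(E\otimes\mathcal M^*(E))\le700\big[\operatorname{tr}\rho_1E^2-\operatorname{tr}\rho_2(E\otimes E)\big].$$

Sum this inequality over the elements $E=E_a$ of a POVM. The number $c=1-\sum_a\operatorname{tr}\rho_1E_a^2$ is nonnegative. Adding $c$ to the left side and $700c$ to the right side proves the theorem. ∎
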